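# Geometric designs do not minimize p-rank: a disproof of Hamada's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamada conjectured in 1973 that the design of points and $d$-dimensional subspaces of $PG(n,q)$ or $AG(n,q)$ has the smallest $p$-rank among all 2-designs with its parameters. We disprove this with a simple $2$-$(341,21,21)$ design. More generally, for every $q$ and all large $n$, the conjecture fails in both geometries for every $d$ with $2\le d\le n-2$. For $q=2$ this range is best possible. When $d/n$ stays away from $0$ and $1$, the conjecture fails by a power of the rank.

## 1. Introduction

Let $q=p^t$ with $p$ prime. For $G\in\{AG,PG\}$, let $G_d(n,q)$ be the 2-design of points and $d$-dimensional subspaces of $G(n,q)$. Its index is the Gaussian coefficient $\lambda={n-1\brack d-1}$. For a design $\mathcal D$ on $v$ points, $\operatorname{rk}\mathcal D$ is the rank of its incidence matrix in characteristic $p$. Its *corank* $v-\operatorname{rk}\mathcal D$ is the dimension of the associated majority-logic decodable code. A design is *simple* if it has no repeated blocks.

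Hamada [7] computed $\operatorname{rk}G_d(n,q)$. He conjectured that every 2-design $\mathcal D$ with the same parameters satisfies
$$\operatorname{rk}\mathcal D\ge \operatorname{rk}G_d(n,q),\tag{H}$$
with equality only for the geometric design.

**Previous results.** The conjecture was proved for $q=2$, $d=n-1$ by Hamada and Ohmori [8], and for $PG_1(n,2)$ and $AG_1(n,3)$ by Doyen, Hubaut and Vandensavel [6]. Teirlinck [13] proved its analogue for $AG_2(n,2)$ among 3-designs.

The uniqueness clause is known to be false. Non-geometric designs of *equal* rank were given by Tonchev [14] and by Harada, Lam and Tonchev [9]. Infinite families were given by Jungnickel and Tonchev [10] and by Clark, Jungnickel and Tonchev [5].

The inequality (H), often called the weak Hamada conjecture, has remained open; to my knowledge no simple design violating it was known. See [3, 12] for its connection with locally correctable codes. Kothari and Manohar [12] proved it for $AG_1(n,4)$ up to a constant factor in the corank.

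**New results.**

**Theorem 1.** For every prime power $q$ there is $n_0(q)$ with the following property. If $n\ge n_0(q)$, $2\le d\le n-2$ and $G\in\{AG,PG\}$, then there is a simple 2-design with the parameters of $G_d(n,q)$ and strictly smaller $p$-rank.

The design $AG_1(n,2)$ is determined by its parameters. So Theorem 1 and [6, 8] settle the binary case for large $n$: (H) holds if and only if $d\in\{1,n-1\}$.

**Theorem 2.** If $d\ge2$ and $q^d\ge16$, there is an explicit simple 2-design with the parameters of $PG_d(2d,q)$ and strictly smaller $p$-rank.

**Theorem 3.** Fix $q$ and $G$.

(a) For each $\varepsilon>0$ there is $\theta>0$ such that, for large $n$ and $\varepsilon n\le d\le(1-\varepsilon)n$, some simple 2-design with the parameters of $G_d(n,q)$ has rank at most $(\operatorname{rk}G_d(n,q))^{1-\theta}$.

(b) For fixed $d\ge2$ and $n\to\infty$, some such design has corank $\Omega(n^{q^d-2})$. The geometric corank is $O(n^{d(q-1)})$ for $PG$ and $O(n^{d(q-1)-1})$ for $AG$.

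These theorems do not address $d=1$ or $d=n-1$ for $q>2$; in particular they say nothing about projective planes. They also do not address the variant in which $AG_d(n,2)$ is compared only with 3-designs.

**A counterexample on 341 points.** Take as points the 85 points of $PG(3,4)$ and the 256 points of $AG(2,16)$. Assign to each of the $357=17\cdot21$ lines $\ell$ of $PG(3,4)$ one of the 17 parallel classes of $AG(2,16)$, using each class 21 times. The blocks are the planes of $PG(3,4)$ and the sets $\ell\cup L$, where $L$ is a line in the class assigned to $\ell$.

The blocks are distinct and have 21 points. Two points of $PG(3,4)$ lie in $5+16$ blocks, and every other pair also lies in 21 blocks. So this design has the parameters of $PG_2(4,4)$. Restricting the blocks to the two parts and using Hamada's formula, its 2-rank is at most
$$\operatorname{rk}PG_1(3,4)+\operatorname{rk}AG_1(2,16)=61+81=142<146=\operatorname{rk}PG_2(4,4).$$

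**Method.** A family of subspaces can cover the points evenly and still span a smaller code than all subspaces do. Chandler, Sin and Xiang [4] computed this drop for totally isotropic subspaces in characteristic two. We use families coming from field extensions, and turn them into simple designs at a cost in rank smaller than the drop. Proposition 7 extends the idea of regluing blocks along a hyperplane from [10, 11]. Proposition 9 is a variant of the standard inflation by transversal designs.

Throughout, $c=n-d$. Implied constants may depend on $q$.

## 2. The geometric codes

Let $K=\overline{\mathbb F}_p$. The *code* of a design is the $K$-span of the indicator functions of its blocks, and its dimension is the rank. The corank is the dimension of the space of functions that sum to zero on every block.

Let $V=\mathbb F_q^N$, where $N=n$ for $AG$ and $N=n+1$ for $PG$. Functions on the projective space $P(V)$ are viewed as scalar-invariant functions on $V\setminus\{0\}$. Write $C$ for the code of $G_d(n,q)$.

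A monomial is *reduced* if each exponent is less than the order of the field over which its variable ranges. The *twists* of a reduced monomial $f$ are the reduced forms of the powers $f^{p^i}$. They arise by cyclically shifting the base-$p$ digits of the exponents. The *height* of $f$ is the largest degree of a twist. The *weight* of $f$ is the sum of all base-$p$ digits of its exponents.

We use the monomial form of Hamada's theorem; see [2] and [1, Chapter 5].

**Fact 4.** The code of $AG_d(n,q)$ has as a basis the reduced monomials in $n$ variables of height at most $c(q-1)$. The code of $PG_d(n,q)$ has as a basis the reduced monomials in $n+1$ variables of height at most $c(q-1)$ and degree divisible by $q-1$. In particular, $\operatorname{rk}AG_1(2,p^h)=\binom{p+1}2^h$.

Let $A(n,c)$ be the number of vectors in $\{0,\dots,p-1\}^n$ with sum at most $c(p-1)$.

**Lemma 5.**

(a) If $f_0,\dots,f_{t-1}$ are forms of degree $c(p-1)$ over $K$, then $\prod_i f_i^{p^i}\in C$.

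(b) $\dim C\ge A(n,c)^t$.

(c) The corank of $G_d(n,q)$ is at most $t\binom{n+1+D}{D}$, where $D=d(q-1)$ for $PG$ and $D=d(q-1)-1$ for $AG$.

(d) Write $V$ as any product of extension fields of $\mathbb F_q$, with one coordinate for each factor. The indicator of a flat of codimension at most $c$ is a combination of reduced monomials of weight at most $ct(p-1)$.

*Proof.* (a) We may assume the $f_i$ are monomials. The product has degree $c(q-1)$, and its $p$-th power is, as a function, a product of the same kind. Reduction lowers the degree by a multiple of $q-1$.

(b) A monomial whose digits in each of the $t$ positions sum to at most $c(p-1)$ has height at most $c(q-1)$. This gives the affine bound, and the affine code is a restriction of the projective code.

(c) A basis monomial of the full function space that lies outside $C$ has a twist of degree greater than $c(q-1)$. In the projective case that degree is at least $(c+1)(q-1)$. Replacing each exponent $a$ of the twist by $q-1-a$ gives a monomial of degree at most $D$.

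(d) The indicator is a product of at most $ct$ factors $1-\ell^{p-1}$ with $\ell$ affine over $\mathbb F_p$. Each $\ell$ is a combination of monomials of weight at most one. Weight is subadditive under multiplication followed by reduction. ∎

## 3. Three constructions

Write $V=U\oplus T$ with $\dim T=j$. In the affine case the *fibres* are the sets $\{u\}\times T$. In the projective case, choose a representative $u$ of each point of $P(U)$. The fibres $\{\langle u+x\rangle:x\in T\}$ then partition $P(V)\setminus P(T)$. Each fibre is identified with $T$.

The *trace* of a geometric block is the intersection of $T$ with its underlying vector subspace, or with its direction in the affine case. A trace has dimension at least $j-c$.

Fix an $s$-dimensional subspace $E\le T$ and consider the blocks of trace $E$.

> $(*)$ The number of these blocks depends only on $s$. So do the number $\alpha_s$ through a given point of a fibre, and the number through two given points in different fibres. Two points of one fibre with difference $\tau$ lie in $\alpha_s$ of these blocks if $\tau\in E$, and in none otherwise.

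The first assertions follow from the transitivity of the linear or affine group preserving $T$ on the configurations involved. The last is immediate.

A *thinning* of $T$ is a choice, for each $0\le s\le j$, of a nonempty set $\mathcal F_s$ of $s$-subspaces of $T$ such that:

- all nonzero vectors of $T$ lie in equally many members of $\mathcal F_s$;
- $\mu_s={j\brack s}/|\mathcal F_s|$ is an integer.

Thus $\mu_s$ copies of $\mathcal F_s$ cover each nonzero vector exactly as often as all $s$-subspaces do. Any $\mathcal F_s$ left unspecified consists of all $s$-subspaces. A geometric block is *admissible* if its trace belongs to the thinning. Let $C'\subseteq C$ be the span of the admissible blocks.

**Lemma 6.** Identify $T$ with $\mathbb F_{q^j}$. Let $0<s<j$ and $g=\gcd(j,s)$, and let $E$ be an $\mathbb F_{q^g}$-subspace of $\mathbb F_q$-dimension $s$. Then $\{aE:a\in T^\times\}$ is a valid choice of $\mathcal F_s$.

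*Proof.* The group $T^\times$ is transitive on nonzero vectors. The stabilizer of any $s$-subspace, together with $0$, is a field over which that subspace is a vector space. It therefore lies in $\mathbb F_{q^g}$. Hence every orbit of $s$-subspaces has length divisible by $(q^j-1)/(q^g-1)$, which is the length of the orbit of $E$. ∎

**Proposition 7 (projective construction).** For every thinning there is a simple design with the parameters of $PG_d(n,q)$ whose blocks have the form
$$P(E)\cup\bigl(P(S)\setminus P(T)\bigr),\tag{1}$$
where $P(S)$ is admissible, $E\le T$ and $\dim E=\dim(S\cap T)$. Its rank is at most
$$\dim\bigl(C'|_{P(V)\setminus P(T)}\bigr)+R_T,$$
where $R_T$ is the dimension of the code on $P(T)$ spanned by the subspaces of codimension at most $c$ in $T$.

*Proof.* For each $s$ choose a $\mu_s$-to-one map $\sigma$ from the $s$-subspaces of $T$ onto $\mathcal F_s$, taking the identity if $\mu_s=1$. Use the block (1) for each $E$ and each geometric block $P(S)$ of trace $\sigma(E)$.

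By $(*)$, a pair not contained in one fibre is covered as often as in the geometric design. A pair in one fibre with difference $\tau$ is covered
$$\sum_s\alpha_s\,\#\{E:\dim E=s,\ \tau\in\sigma(E)\}$$
times. This is also the geometric count, by the definition of a thinning.

The block (1) determines $E$. It also determines $S$: either $P(S)\setminus P(T)$ spans $S$, or it is empty and $S=\sigma(E)$. So the design is simple. The rank bound follows by restricting to $P(T)$ and to its complement. ∎

In the affine case there is no set $P(T)$ to tell blocks apart. We instead perturb them on a small set. Let $b\le q^{c(n+1)}$ be the number of blocks of $AG_d(n,q)$, and put
$$L=\lfloor2\log_2b\rfloor+1=O(cn).$$

**Proposition 8 (affine construction).** Suppose $q^d\ge16L$. For every thinning there is a simple design with the parameters of $AG_d(n,q)$ and rank at most $\dim C'+64Lq^c$.

*Proof.* For each $s$, take $\mu_s$ copies of the set of admissible flats with $s$-dimensional trace. Call each copy a *batch*. By $(*)$, the batches together form a design with the required parameters.

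Within a batch, the number of blocks through a pair depends only on whether the pair lies in one fibre. We may therefore apply to each batch its own permutation of $V$, provided that this permutation preserves every fibre.

Choose $32Lq^c$ independent pairs $(y,y+\tau)$, with $(y,\tau)$ uniform in $V\times T$. Fix a $d$-flat $S$ whose trace is not $T$. Examine the pairs in order. Accept a pair if $y\in S$, $y+\tau\notin S$, and it is disjoint from all pairs already accepted. While fewer than $L$ pairs have been accepted, the conditional probability of acceptance is at least
$$\tfrac12q^{-c}-4Lq^{-n}\ge\tfrac14q^{-c}.$$
Compare with a binomial variable of mean $8L$. By the Chernoff bound, fewer than $L$ pairs are accepted with probability at most $\exp(-L)<1/b$. So we can fix the pairs in such a way that every such $S$ separates $L$ disjoint pairs among them.

Let $Y$ be the union of all the pairs, so that $|Y|\le64Lq^c$. Let $\Gamma$ be the group of permutations that preserve every fibre and fix every point outside $Y$. Transposing separated pairs shows that the $\Gamma$-orbit of each $S$ as above has at least $2^L$ members.

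Apply independent uniform elements of $\Gamma$ to the batches. Blocks in the same batch remain distinct. Only one batch has trace $T$, so two blocks in different batches coincide with probability at most $2^{-L}<b^{-2}$. Some outcome is therefore simple, and its code lies in $C'+K^Y$. ∎

**Proposition 9 (lifting).** Let $2\le d<n'$ and $n\ge2n'$. Let $\mathcal D'$ have the parameters of $G_d(n',q)$, with repeated blocks allowed. Then some simple design with the parameters of $G_d(n,q)$ has corank at least that of $\mathcal D'$.

*Proof.* Take $\dim T=n-n'$, so that the fibres are indexed by the points of $G(n',q)$. Let $k$ and $\lambda'$ be the block size and index of $\mathcal D'$.

The geometric blocks of trace $0$ are the graphs of the linear (respectively affine) maps from blocks of $G_d(n',q)$ to $T$. Over one block these maps form a subgroup $\Psi\le T^k$ of order $|T|^{d+1}$. Any two coordinates are uniformly distributed over $T^2$ on $\Psi$, and hence on each coset of $\Psi$.

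Delete all blocks of trace $0$. Fix an ordering of each distinct block of $\mathcal D'$, and assign different cosets of $\Psi$ to its copies. There are enough cosets, because $k\ge2d$ gives
$$|T|^{k-d-1}\ge q^{n'(d-1)}\ge\lambda'.$$
For each copy, add the graphs of all maps in its coset. Like the deleted blocks, these graphs cover each pair in different fibres $\lambda'|T|^{d-1}$ times and cover no other pairs.

The graphs are distinct. They also differ from the retained blocks, each of which meets $P(T)$ or contains two points of one fibre. So we have a simple design.

Let $f$ sum to zero on every block of $\mathcal D'$. Extend $f$ to be constant on fibres, and zero on $P(T)$ in the projective case. The extension sums to zero on each graph. It also sums to zero on each retained block, since such a block meets every fibre in a multiple of $q$ points. ∎

## 4. Proof of Theorem 2

Let $n=2d$ and let $T$ be a hyperplane of $V$, identified with $\mathbb F_{q^d}^2$. By Lemma 6, we may take $\mathcal F_d$ to be the one-dimensional $\mathbb F_{q^d}$-subspaces. There is one fibre, and each admissible block meets it in a line of $AG(2,q^d)$ or not at all. Proposition 7 gives a simple design of rank at most
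$$B^t+\operatorname{rk}PG_{d-1}(2d-1,q),\qquad B=\tbinom{p+1}2^d.$$

By Fact 4, the difference $\operatorname{rk}PG_d(2d,q)-\operatorname{rk}PG_{d-1}(2d-1,q)$ counts the basis monomials of $C$ that involve $x_0$. Let $f$ be a reduced monomial in $x_1,\dots,x_{2d}$ of height less than $d(q-1)$. Choose $1\le a\le q-1$ so that $q-1$ divides the degree of $x_0^af$. Every twist of $x_0^af$ has degree divisible by $q-1$ and less than $(d+1)(q-1)$. Hence $x_0^af\in C$.

Let $\beta$ be the number of vectors in $\{0,\dots,p-1\}^{2d}$ with sum $d(p-1)$, and put $A=A(2d,d)=(p^{2d}+\beta)/2$. A monomial has height less than $d(q-1)$ if its $t$ digit sums are at most $d(p-1)$ and not all equal to $d(p-1)$. So there are at least $A^t-\beta^t$ choices of $f$, and it suffices to prove
$$A^t>\beta^t+B^t.\tag{2}$$

If $A-\beta>B$, then (2) holds for all $t$. We have $\beta\le p^{2d-1}$ in general, and $\beta/4^d\le70/256$ when $p=2$ and $d\ge4$. This gives the following bounds.

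| case | $(A-\beta)/p^{2d}$ is at least | $B/p^{2d}$ is at most |
|---|---|---|
| $p\ge5$, $d\ge2$ | $2/5$ | $9/25$ |
| $p=3$, $d\ge3$ | $1/3$ | $8/27$ |
| $p=2$, $d\ge4$ | $93/256$ | $81/256$ |

The remaining cases are $(p,d)=(2,2),(2,3),(3,2)$, where $q^d\ge16$ forces $t\ge2$. The triples $(A,\beta,B)$ are $(11,6,9)$, $(42,20,27)$ and $(50,19,36)$. Each satisfies $A^2>\beta^2+B^2$, which implies (2) for $t\ge2$. ∎

## 5. Proof of Theorem 3(a)

We may assume $\varepsilon\le1/2$. Constants in this section depend on $q$ and $\varepsilon$.

**The geometric rank.** Choose $y\in(0,1]$ so that the distribution $\pi_i=y^i/Z$ on $\{0,\dots,p-1\}$, where $Z=1+y+\dots+y^{p-1}$, has mean $(p-1)\min(c/n,1/2)$. The mean is at most $yp(p-1)/2$, so $y\ge2\varepsilon/p$. Put
$$\Phi=Z^ny^{-c(p-1)}.$$
Then $\log\Phi$ is $n$ times the entropy of $\pi$. Vectors with exactly $\lfloor n\pi_i\rfloor$ entries equal to $i$, for each $i\ge1$, are counted by $A(n,c)$. Stirling's formula and Lemma 5(b) give
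$$\dim C\ge\Phi^t\,n^{-O(1)}.\tag{3}$$

**The thinning.** Put $\delta=\varepsilon/6$. Choose powers of two $J\in(\delta N,2\delta N]$ and $e\in(\delta^2N/2,\delta^2N]$, and let $j=(\lfloor N/J\rfloor-1)J$. For large $n$,
$$\delta N<N-j<4\delta N,\qquad j-c\ge\delta N,\qquad e\mid j.$$
The odd part $j'$ of $j$ is less than $1/\delta$. Thus $ej'$ divides $j$ and $ej'\le j-c$. Put $Q=q^e$ and $m=j/e$, so that $2\le m\le2/\delta^2$. Identify $T$ with $\mathbb F_{q^j}\cong\mathbb F_Q^m$.

Let $j-c\le s<j$ and $g=\gcd(j,s)$. Some $\mathbb F_{q^g}$-subspace of $\mathbb F_q$-dimension $s$ contains an $\mathbb F_Q$-line. This is clear if $e\mid g$. Otherwise $g\mid ej'$, and we take a subspace containing the subfield of order $q^{ej'}$.

Use these subspaces in Lemma 6. Every admissible flat or subspace then meets each coset of $T$ in a union of parallel affine $\mathbb F_Q$-lines.

**The admissible code.** Use $\mathbb F_q$-coordinates on $U$ and $\mathbb F_Q$-coordinates $z_1,\dots,z_m$ on $T$. A reduced monomial is specified by $tN$ base-$p$ digits. Those of its $z$-part form an array with $m$ rows and $et$ columns.

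Consider a monomial occurring in the indicator, on $V$, of an admissible flat or subspace. Its weight is at most $ct(p-1)$ by Lemma 5(d). Its $z$-part has height at most $(m-1)(Q-1)$, by Fact 4 for $AG_1(m,Q)$.

Let $w$ be the least integer with $p^w>m$. The array cannot have $w$ consecutive columns filled with the digit $p-1$. Otherwise some twist of the $z$-part would have degree at least $mQ(1-p^{-w})>(m-1)Q$.

If the digits are drawn independently from $\pi$, a given group of $w$ columns is filled in this way with probability $\eta=(y^{p-1}/Z)^{mw}=\Omega(1)$. There are $\lfloor et/w\rfloor=\Omega(n)$ disjoint groups of consecutive columns. Each monomial of weight at most $ct(p-1)$ has probability at least $y^{ct(p-1)}Z^{-tN}$. Therefore
$$\dim C'\le y^{-ct(p-1)}Z^{tN}(1-\eta)^{\lfloor et/w\rfloor}\le\Phi^t\exp(-\Omega(n)).$$

**The additional terms.** In the projective case, Lemma 5(d) applied to $T$ gives
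$$R_T\le y^{-ct(p-1)}Z^{tj}\le\Phi^t\exp(-\Omega(n)).$$
In the affine case $q^d\ge16L$ for large $n$. Also $\Phi=Z^d(Zy^{-(p-1)})^c\ge(1+y)^dp^c$, so $64Lq^c\le\Phi^t\exp(-\Omega(n))$.

Propositions 7 and 8, together with (3), give simple designs of rank at most $\exp(-\Omega(n))\dim C$. Since $\dim C\le q^{n+1}$, this proves Theorem 3(a). ∎

## 6. Small codimension

**Proposition 10.** There is $\varepsilon=\varepsilon(q)>0$ such that the conclusion of Theorem 1 holds whenever $2\le c\le\varepsilon n$, except possibly for $PG_{n-2}(n,2)$.

*Proof.* Put $\rho=n/c$, which we may assume is large in terms of $q$. Let $e$ be the power of two with $c\le e<2c$, and put $Q=q^e$. Let $m\ge2$ be a power of two with $j=me\le n/2$. Take $T=\mathbb F_{q^j}\cong\mathbb F_Q^m$, with coordinates $z_1,\dots,z_m$.

For $j-c\le s<j$, the number $g=\gcd(j,s)$ is a power of two dividing $j-s$. Hence $g\mid e$. So in Lemma 6 we can take $E$ to contain an $\mathbb F_Q$-hyperplane.

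An admissible flat or subspace then meets each set $\{u\}\times T$ in a union of parallel affine $\mathbb F_Q$-hyperplanes. Consequently every function in $C'$ has reduced degree at most $Q-1$ in $z$ on each such set. In the projective case we consider only $u\ne0$.

Now consider the functions
$$(z_az_{a'}^{p-1})^{Q/p}\prod_{i=0}^{t-1}h_i(u)^{p^i},\qquad 1\le a<a'\le m.\tag{4}$$
Here $h_i$ is a squarefree monomial on $U$, of degree $c(p-1)$ for $i<t-1$ and of degree $c(p-1)-p$ for $i=t-1$. Each $z_a^{Q/q}$ is $\mathbb F_q$-linear, so the first factor is the $p^{t-1}$-th power of a form of degree $p$. By Lemma 5(a), the functions (4) lie in $C$.

They are distinct reduced monomials of degree $Q$ in $z$. Any nontrivial combination therefore has degree $Q$ on some $\{u\}\times T$. Unless $(q,c)=(2,2)$, they all vanish at $u=0$, so this $u$ is nonzero. In all cases under consideration it follows that
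$$\dim C-\dim C'\ge\tbinom m2H,$$
where $H$ is the number of choices of $(h_0,\dots,h_{t-1})$.

Since $\dim U\ge n/2$ and $c-2\le c(p-1)-p\le\frac12\dim U$, we have
$$H\ge\tbinom{\dim U}{c-2}\ge(\rho/2)^{c-2}.$$
If $c=2$ and $q>2$, we also have $H\ge n/2$.

In the projective case take $m=2$. Then $R_T<q^{4c}<H$ for large $\rho$, because $c-2\ge c/3$ when $c\ge3$. Proposition 7 gives the result.

In the affine case choose $m$ with $n/4<me\le n/2$. Then $m>\rho/8$, so $\binom m2H\ge\frac14(\rho/8)^c$. For large $\rho$ this exceeds $64Lq^c=O(c^2\rho q^c)$, uniformly in $c\ge2$. Also $q^d\ge16L$. Proposition 8 gives the result. ∎

## 7. Small dimension

Put $Q=q^d$ and $m=\lfloor n/(2d)\rfloor$, and assume $m\ge2$. We claim that some simple design with the parameters of $G_d(n,q)$ has corank at least
$$\binom{m+Q-2}{m}.\tag{5}$$

This number is the dimension of the space of polynomials of degree at most $Q-2$ on $\mathbb F_Q^m$. These polynomials sum to zero on every affine line.

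In the affine case, a suitable multiple of $AG_1(m,Q)$ has the parameters of $AG_d(md,q)$. In the projective case, apply Proposition 7 to $PG_d(md,q)$, with $T=\mathbb F_Q^m$ a hyperplane and $\mathcal F_d$ its one-dimensional $\mathbb F_Q$-subspaces. Regard the polynomials as functions on the unique fibre, and extend them by zero on $P(T)$.

In both cases we obtain a design with the parameters of $G_d(md,q)$ and corank at least (5). Proposition 9 proves the claim. Together with Lemma 5(c), this proves Theorem 3(b).

**Proposition 11.** There is $\varepsilon=\varepsilon(q)>0$ such that the conclusion of Theorem 1 holds whenever $2\le d\le\varepsilon n$, except possibly for $PG_2(n,2)$.

*Proof.* We may assume that $m$ is large in terms of $q$. Let $D$ be as in Lemma 5(c), and put $r=5qd$. Choose $d_0=d_0(q)$ so that $Q-2\ge r^22^{d/2}$ for all $d\ge d_0$.

Suppose $d<d_0$. From $q^d\ge1+d(q-1)+\binom d2(q-1)^2$ we get $Q-2>D$, except for $PG_2(n,2)$. So (5) exceeds the geometric corank for large $m$.

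Suppose $d\ge d_0$. Since $D\ge d/2$ and $n+1\le2d(m+1)$, the geometric corank is at most
$$t\bigl(3(4m+5)\bigr)^D\le m^{2qd}.$$
If $m\ge r^2$, then (5) is at least $\binom{m+r}r\ge m^{r/2}>m^{2qd}$. If $m<r^2$, then (5) is at least $((Q-2)/m)^m\ge2^{dm/2}$. This exceeds $m^{2qd}$ for large $m$. ∎

## 8. The two remaining binary families

Let $q=2$, and identify $P(V)$ with $V\setminus\{0\}$. Put $X=|T|$ and $Y=|U|$.

### 8.1 Planes

**Proposition 12.** There are simple designs with the parameters of $PG_2(n,2)$ and corank $\Omega(n^3)$. The geometric corank is $O(n^2)$.

*Proof.* Let $m=\lfloor n/10\rfloor\ge3$. By Proposition 9, it suffices to find a design with the parameters of $PG_2(5m-1,2)$ and corank at least $m\binom m2$, with repeated blocks allowed.

Take $U=\mathbb F_2^m$ and $T=\mathbb F_{16}^m$. Start with the design of Proposition 7 in which $\mathcal F_2$ consists of the one-dimensional $\mathbb F_4$-subspaces. Make two replacements.

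*Trace of dimension one.* Fix a line $\{u_1,u_2,u_3\}$ of $P(U)$. The blocks projecting onto it cover each pair in two different fibres over the line $X-1$ times. They cover each pair within one of these fibres $X/2$ times. They also cover each pair joining $P(T)$ to one of these fibres $X/2$ times.

Replace them as follows. For $\tau\in T\setminus\{0\}$ and $\gamma\in\mathbb F_{16}^3$, consider the family of blocks
$$\{\tau\}\cup\bigcup_{i=1}^3\{u_i\}\times\bigl(a+\gamma_i\tau+\{0,\tau\}\bigr),\qquad a\in T/\{0,\tau\}.\tag{6}$$
This family partitions the three fibres. For each $\tau$, take it once with $\gamma=0$, and $X/2-1$ times with a fixed $\gamma$ whose entries are distinct modulo $\mathbb F_2$.

The two counts equal to $X/2$ are preserved. A pair $(u_i,x),(u_l,x')$ with $i\ne l$ is covered $2(X/2-1)+1$ times if $x\ne x'$, and $X-1$ times if $x=x'$. So all counts are preserved.

*Trace zero.* For each three-dimensional subspace $W\le U$, choose an injective additive map $\gamma:W\to\mathbb F_{16}$. Replace the $X^3$ blocks projecting onto $W$ by $X$ copies of each block
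$$\{(u,a+\gamma(u)\tau):u\in W\setminus\{0\}\},\qquad a,\tau\in T.\tag{7}$$
Each pair in different fibres over $W$ is still covered $X$ times.

Now let $f(u,z)=\ell(u)h(z)$, where $\ell$ is a coordinate on $U$ and $h=z_iz_l$ with $i<l$. These $m\binom m2$ functions are independent and vanish on $P(T)$. In characteristic two, $\gamma\mapsto h(a+\gamma\tau)$ is a constant plus an additive function. This has three consequences.

- The function $h$ sums to zero on every affine $\mathbb F_4$-line. This handles the blocks with two-dimensional trace.
- The sum of $h$ over $a+\gamma_i\tau+\{0,\tau\}$ is independent of $i$. Since $\sum_i\ell(u_i)=0$, the function $f$ sums to zero on (6).
- The function $u\mapsto\ell(u)h(a+\gamma(u)\tau)$ has degree at most two on $W\cong\mathbb F_2^3$ and vanishes at $0$. So $f$ sums to zero on (7).

Thus $f$ sums to zero on every block. ∎

### 8.2 Codimension two

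Call a multiset of functions $I\to\mathbb F_4$ *uniform* if, for all distinct $i,i'\in I$, the differences of the values at $i$ and $i'$ are equidistributed. The next lemma is the standard signed-solution argument, as used for designs by Graver–Jurkat and Wilson.

**Lemma 13.** For a fixed finite set $I$ with $|I|\ge2$, uniform multisets exist of every sufficiently large size divisible by $4$.

*Proof.* Fix a pair $i,i'$. Let $[a,a']$ be the function with values $a,a'$ at $i,i'$ and zero elsewhere. The signed multiset
$$\Delta(a,a')=[a,a']-[a,0]-[0,a']+[0,0]$$
has size zero and contributes nothing to the differences at any other pair.

Let $\omega\in\mathbb F_4\setminus\mathbb F_2$. At the pair $i,i'$, the combination $\Delta(1,\omega)-\Delta(1,1)-\Delta(\omega,\omega)$ contributes each nonzero difference once, and zero with multiplicity $-3$. Summing over all pairs and adding four zero functions gives a signed uniform multiset of size $4$.

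The set of all $4^{|I|}$ functions is uniform. Adding enough copies of it gives a genuine uniform multiset of size congruent to $4$ modulo $4^{|I|}$. This size and $4^{|I|}$ have greatest common divisor $4$, so unions give all large multiples of $4$. ∎

**Proposition 14.** For large $n$ there is a simple design with the parameters of $PG_{n-2}(n,2)$ and rank at most $\frac7{16}n^2+O(n)$. The geometric rank is $\frac12n^2+O(n)$.

*Proof.* Choose $j$ even with $4\le j-\dim U\le7$. Write $T=\mathbb F_4^{j/2}$ and $U=\mathbb F_4^m\oplus U_0$, where $\dim U_0\in\{3,4\}$. Then $4^{m+1}$ divides $Y/2$, and $4^m\ge Y/16$.

Let $M'$ be a multiple of $Y/2$ with $M'/4^m$ large. Define $\Psi(M')$ to be the multiset of functions
$$\psi(u',u_0)=\vartheta(u')+\gamma(u_0).$$
Here $\vartheta$ runs over the $\mathbb F_4$-linear functionals on $\mathbb F_4^m$, and $\gamma$ runs over a uniform multiset of size $M'/4^m$ on $U_0$, given by Lemma 13. Then $\Psi(M')$ is a uniform multiset of size $M'$ on $U$.

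Choose a defining functional $\varphi$ for each of the $(X-1)/3$ $\mathbb F_4$-hyperplanes of $T$, and fix one of them, $\varphi_0$. Let $f_1,f_2,f_3$ be the nonzero $\mathbb F_2$-linear functionals vanishing on $\ker\varphi_0$. We modify the geometric blocks according to the codimension of their trace in $T$.

*Codimension zero.* Keep these blocks.

*Codimension one.* These blocks are
$$P(\ker f)\cup\{(u,x):u\in U_1\setminus\{0\},\ f(x)=\ell(u)\},$$
where $f\ne0$ is a functional on $T$, $U_1$ is a hyperplane of $U$, and $\ell$ is a functional on $U_1$. For fixed $f$, each point of a fibre lies in $\kappa=Y(Y-2)/8$ of them. In the second set only, replace $f$ by $\sigma(f)\in\{f_1,f_2,f_3\}$, where $\sigma$ takes each value $(X-1)/3$ times.

*Codimension two.* There are $\nu=(X-1)(X-2)/6$ such traces, each belonging to $Y^2$ blocks. Delete these blocks. Put
$$M=\frac{XY^2}8-\frac Y2,\qquad M_{\varphi_0}=M-\frac{2\kappa(X-1)}3,\qquad M_\varphi=M\quad(\varphi\ne\varphi_0).$$
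These numbers are multiples of $Y/2$, are positive of order $XY^2$, and satisfy $\sum_\varphi M_\varphi=\nu Y^2/4$.

For each $\varphi$ and each $\psi\in\Psi(M_\varphi)$, the four sets
$$\{(u,x):u\ne0,\ \varphi(x)+\psi(u)=a\},\qquad a\in\mathbb F_4,\tag{8}$$
partition $P(V)\setminus P(T)$. Any one part determines the partition, by translation along $T$. The partition determines $\varphi$ and $\vartheta$. Hence each partition occurs at most $M/4^m\le2XY\le X^2/8\le\nu$ times.

List the partitions with equal ones consecutive. Assign the $\nu$ subspaces $E$ of codimension two in $T$ to them cyclically, and adjoin $P(E)$ to the four parts. Each $E$ is used for $Y^2/4$ partitions, and equal partitions receive different subspaces. All resulting blocks are distinct, as are the blocks of the other two types.

*Pair counts.* The number and size of the blocks are unchanged. So are the counts for pairs meeting $P(T)$. The counts for pairs in different fibres are unchanged by $(*)$ and the uniformity of $\Psi(M_\varphi)$.

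Consider a pair in one fibre with difference $\tau$. Let $\chi=1$ if $\varphi_0(\tau)=0$, and $\chi=0$ otherwise. The blocks of the first type contribute a constant. The other two types contribute
$$\frac{\kappa(X-1)}3(1+2\chi)+\frac{M(X/4-1)}3-\frac{2\kappa(X-1)}3\chi,$$
which is independent of $\tau$. All pairs within fibres therefore have the same count. It equals $\lambda$, since the total number of covered pairs is unchanged.

*Rank.* On $P(T)$, the indicators are polynomials of degree at most two over $\mathbb F_2$. These span a space of dimension $j^2/2+O(n)$.

Off $P(T)$, the indicator of (8) is $1+\zeta\cdot\zeta^2$, where $\zeta=\varphi(x)+\vartheta(u')+\gamma(u_0)+a$. Let $z_i$ and $u'_l$ be the $\mathbb F_4$-coordinates of $x$ and $u'$. Off $P(T)$, the indicators of all blocks lie in the span of the following functions:

- polynomials of degree at most two in the binary coordinates of $U$, of dimension $(N-j)^2/2+O(n)$;
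- the $j^2/4$ functions $z_iz_l^2$;
- the $jm$ functions $z_i(u'_l)^2$ and $z_i^2u'_l$;
- products of an $\mathbb F_2$-affine function on $V$ with some $f_i$ or with a function of $u_0$, which span a space of dimension $O(n)$.

Since $j=n/2+O(1)$ and $m=n/4+O(1)$, the rank is at most
$$\left(\tfrac18+\tfrac18+\tfrac1{16}+\tfrac18\right)n^2+O(n)=\tfrac7{16}n^2+O(n).$$
By Fact 4, the geometric rank is $1+N+\binom N2$. ∎

## 9. Proof of Theorem 1

Choose $\varepsilon>0$ small enough for Propositions 10 and 11, and let $n$ be large. Propositions 11 and 12 cover $2\le d\le\varepsilon n$. Theorem 3(a) covers $\varepsilon n\le d\le(1-\varepsilon)n$. Propositions 10 and 14 cover $(1-\varepsilon)n\le d\le n-2$. ∎
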